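\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{assumption}{A Priori Assumption}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\const}{\mathrm{const}}

\title{The Overturning of Arbitrarily Small Waves on a Circular Vortex Patch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study vortex patch solutions of the 2D Euler equations near the Rankine vortex. For some $\alpha>0$ we construct smooth patches, arbitrarily close to the disk in $C^{1,\alpha}$, whose boundary turns over in finite time: at one of its points the outer normal comes to point almost exactly at the center. Data of slope $O(\epsilon)$ do so within time $O(\epsilon^{-2})$. The proof uses an unknown that suffers no quadratic change over a wave period, a modulation equation for the stretching of the boundary, and scale by scale estimates of the remainder.
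\end{abstract}

\maketitle

\section{Introduction}

A vortex patch is a solution of the incompressible Euler equations in the plane whose vorticity is constant on a bounded region $\Omega(t)$ and zero elsewhere. Take the constant to be $2$, let $\Omega(t)$ be simply connected, and parametrize its boundary counterclockwise by $z(\xi,t)\in\mathbb C$, where $\xi\in\T=\mathbb R/2\pi\mathbb Z$ is a Lagrangian label. By the Biot--Savart law and the Cauchy--Pompeiu formula,
\begin{equation}\label{CD}
\overline z_t=-iP_z\overline z,\qquad
P_zf(\xi)=-\frac1{2\pi i}\int_\T\frac{f(\xi')-f(\xi)}{z(\xi')-z(\xi)}\,z_\xi(\xi')\,d\xi' .
\end{equation}
A boundary of class $C^{1,\alpha}$, or $C^\infty$, stays in that class for all positive and negative times \cite{Ch,BC}. The Rankine vortex is the solution $z=e^{i(\xi+t)}$. Kelvin \cite{Ke} computed its linear vibrations. In the frame rotating with the fluid they all have frequency $\pm1$, so they do not disperse.

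This paper concerns the fate of these waves when their slope $\epsilon$ is small but finite. The disk is stable with respect to the area of the symmetric difference \cite{WP,SV}. Nevertheless, computations going back to Deem and Zabusky \cite{DZ} show boundary waves steepening and folding over into filaments. On the basis of numerics and a weakly nonlinear expansion, Dritschel \cite{Dr} argued that disturbances of arbitrarily small slope do this, after a time of order $\epsilon^{-2}$. The cubic amplitude equation behind this prediction was studied further in \cite{BH,DCG}.

The rigorous results on the $\epsilon^{-2}$ time scale have been lower bounds for the time of breaking: see \cite{HI} for the Burgers--Hilbert model and \cite{HMSZ} for vorticity fronts. Choi and Jeong \cite{CJ} proved growth of the perimeter for patches that are close to a Kelvin wave in measure, but not in slope. Other constructions of small scales use a wall \cite{KL} or start from a corner \cite{EJ,EJo}. For a related free boundary problem, water waves with constant vorticity, a transfer of energy to high frequencies was recently obtained in \cite{LMMT}. To our knowledge it has remained open whether a patch arbitrarily close to the disk in some $C^{1,\alpha}$ can overturn, or even reach a slope of fixed size.

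We show that it can overturn (Theorem \ref{Main}). Our starting point is the method by which Totz and Wu \cite{TW}, building on \cite{Wu}, justified the modulation approximation for water waves. They pass to an unknown and a label for which the evolution has no quadratic terms. They then carry out the multiscale analysis and the remainder estimates in those variables, even though the change of label becomes large on the $\epsilon^{-2}$ time scale. Here the unknown is a complexified curvature $\zeta$, multiplied by $|z_\xi|^2$. Over one period it changes by a cubic amount, which is moreover almost local in scale. For data spread thinly over many scales it is therefore nearly frozen, and only the stretching factor $|z_\xi|$ is modulated. The modulation equation yields a Riccati inequality, which connects slope $\epsilon$ to a small fixed slope. An explicit solution then leads from that slope to overturning.

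Several other ideas are borrowed. The use of a slow logarithmic variable, at the price of a small H\"older exponent, is due to Elgindi \cite{El}, and a reduced system in such a variable describes corners of patches in \cite{EJo}. Hierarchies in which each scale amplifies the next appear in \cite{CMZ} and, for a problem with periodic linear flow, in Moschidis \cite{Mo}.

Our exponent $\alpha$ is small, and we do not treat data that are small in $C^2$. Some selection of the data is unavoidable, since there are uniformly rotating patches arbitrarily near the disk \cite{Bu}.

\section{The Main Equations}

In this section we fix notation and extract the leading part of \eqref{CD} at each distance from the marked particle $\xi=0$. Write
\begin{equation}\label{lt}
z_\xi=ie^{i(\xi+t)}q,\qquad q=e^{\ell+i\theta}.
\end{equation}
The operator $P_z$ annihilates constants, commutes with $z_\xi^{-1}\partial_\xi$, and is unchanged by similarities $z\mapsto cz+c'$. Differentiating \eqref{CD} therefore gives
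\begin{equation}\label{W}
\theta_t=\Re W-1,\qquad \ell_t=\Im W,\qquad W:=e^{2i(\xi+\theta)}P_ze^{-2i(\xi+\theta)} .
\end{equation}
For the circle $z=e^{i\xi}$ we have $W=1$, and $P_z$ is the projection $P_0$ onto negative frequencies. With $H$ the Hilbert transform, of symbol $-i\,\mathrm{sgn}$, put
\[
a:=-2iP_0\theta=-H\theta-i\theta+\const .
\]
Let $x(\xi)$ be normalized arclength, so that $x(0)=0$ and $x_\xi=2\pi e^\ell/\int_\T e^\ell$. Define
\begin{equation}\label{zeta}
\varkappa:=1+\theta_\xi-x_\xi,\qquad \zeta:=W_\xi-2i(1+\theta_\xi)W+2ix_\xi .
\end{equation}
Since $1+\theta_\xi=\partial_\xi\arg z_\xi$, the forms $\varkappa\,d\xi$ and $\zeta\,d\xi$ do not depend on the parametrization. They are invariant under similarities and vanish for circles.

We will also need complex solutions. These arise on replacing $\overline z$ in \eqref{CD} and in its conjugate by an independent unknown $z^*$. Then $\ell,\theta$ are the complex functions defined by \eqref{lt} and $z^*_\xi=-ie^{-i(\xi+t)}e^{\ell-i\theta}$. Equation \eqref{W} holds with $\Re W=(W+W^*)/2$ and $\Im W=(W-W^*)/2i$, where $W^*$ is the conjugate of the $W$ formed from $\overline\ell,\overline\theta$.

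On a chord-arc curve of class $C^{1,\alpha}$ the operator $P_z$ is bounded on $C^\alpha$ (Plemelj--Privalov) and on $L^2$. By the commutation property, the system for $(z,z^*)$ is thus a holomorphic ordinary differential equation in $C^{1,\alpha}$ and in $H^s$, $s=2,3,\dots$. An $H^2$ solution continues as long as the curves remain chord-arc and bounded in some $C^{1,\alpha}$, because the equation is then linearly bounded in $H^2$.

\subsection{Norms on Dyadic Shells}

Let $|\xi|$ be the distance to $0$ in $\T$. For $j\ge0$ let $r_j=2^{-j}\pi$, $D_j=\{r_{j+1}\le|\xi|\le r_j\}$ and $f_j=f(r_j)$. Set
\[
|g|_j=r_j^{1/2}\|g\|_{L^2(D_j)},\qquad \|f\|_j=\sup_{D_j}|f|+|f'|_j ,
\]
and let $[f]_0=\|f\|_0$ and $[f]_j=\|f-f_j\|_j$ for $j\geq1$. Note that $[f]_j$ compares the two sides of the origin.

Fix $\gamma=1/10$. The \emph{envelope} of a parametrized curve, and two quantities formed from it, are
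\[
\omega_j=\sup_k2^{-\gamma|k-j|}\big([\ell]_k+[\theta]_k\big),\qquad L=\sum_j\omega_j,\qquad \beta_j=\omega_j(\omega_j+2^{-\gamma j}).
\]
If $[f]_k\le\omega_k$ for all $k$, summing geometric series gives
\begin{equation}\label{sum}
\|f-f_j\|_k\lesssim 2^{\gamma|k-j|}\omega_j,\qquad \|f\|_j\lesssim\sum_{k\le j}\omega_k\lesssim2^{\gamma j}\omega_j .
\end{equation}
For the rest of this section we make the following

\begin{assumption}
The real or complex solution is of class $H^2$ and satisfies $|\ell|,|\Im\theta|\le M$ and $\sup_j\omega_j\le c(M)$, where $c(M)$ is sufficiently small. Constants may depend on $M$.
\end{assumption}

The next estimate is proved in Appendix B.

\begin{proposition}\label{Cauchy}
The curve is chord-arc. With $\langle f\rangle_j=\sum_k2^{-|k-j|/2}[f]_k$,
\[
[P_0f]_j\lesssim\langle f\rangle_j,\qquad [(P_z-P_0)f]_j\lesssim\omega_j\langle f\rangle_j .
\]
\end{proposition}

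\subsection{The Leading Part of the Equations}

\begin{proposition}\label{Lead}
We have $[a]_j\lesssim\omega_j$, and $|W-1|\lesssim\sum_{k\le j}\omega_k$ on $D_j$. As long as $|W|\le M$, we also have
\begin{gather}
[W-1]_j\lesssim\omega_j,\qquad \omega_j(t)\le e^{C|t|}\omega_j(0),\label{grow}\\
|W_\xi-a_\xi-2i\theta_\xi W|_j+|\zeta-a_\xi|_j+|\partial_t(e^{it+2\ell}a_\xi)|_j\lesssim\beta_j .\label{approx}
\end{gather}
\end{proposition}

\begin{proof}
The bound for $a$ is contained in Proposition \ref{Cauchy}. By that proposition and \eqref{sum}, the function
\[
e^{-2i(\xi+\theta)}W-e^{-2i\xi}=P_z\big(e^{-2i\xi}(e^{-2i\theta}-1)\big)+(P_z-P_0)e^{-2i\xi}
\]
has $[\,\cdot\,]_j\lesssim\omega_j$. The pointwise bound for $W-1$ follows from \eqref{sum}.

Now fix $j$ and write $f=O_j$ if $\|f\|_k\lesssim2^{2\gamma|k-j|}\beta_j$ for all $k$. Proposition \ref{Cauchy} shows that $P_0$ and $P_z$ map $O_j$ to $\const+O_j$. With $\vartheta=\theta-\theta_j$, we have by \eqref{sum}
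\[
e^{-2i(\xi+\vartheta)}=e^{-2i\xi}-2i\vartheta+O_j .
\]
Also $[(P_z-P_0)(e^{-2i\xi}-2i\theta)]_k\lesssim\beta_k\le2^{2\gamma|k-j|}\beta_j$. Hence, for some constant $C_j$,
\[
W=e^{2i(\xi+\vartheta)}\big(e^{-2i\xi}+C_j+a-a_j+O_j\big).
\]
Evaluating at $r_j$ gives $C_j=e^{-2ir_j}(W_j-1)+O(\beta_j)$. Since $|W_j-1|\lesssim2^{\gamma j}\omega_j$, we have $(W_j-1)(e^{2i(\xi-r_j)}-1)=O_j$. Multiplying out,
\begin{equation}\label{exp}
W=W_j+2iW_j\vartheta+a-a_j+O_j .
\end{equation}
This gives the first part of \eqref{grow}. The second part follows from \eqref{W} and Gronwall's inequality.

Differentiating \eqref{exp} on $D_j$ bounds the first term in \eqref{approx}. The remaining part $-2i(W-1)+2i(x_\xi-1)$ of $\zeta$ is $O(2^{\gamma j}\omega_j)$ on $D_j$, so its norm $|\cdot|_j$ is $O(\beta_j)$. This bounds the second term.

Finally, the real part of \eqref{exp} reads
\[
\theta_t=\const-2(\ell_t)_j\,\theta-H\theta+O_j .
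\]
Apply $-2iP_0$ and use $P_0H=iP_0$ to obtain $a_t=\const-(i+2(\ell_t)_j)a+O_j$. Differentiate on $D_j$, where $\ell_t-(\ell_t)_j=O(\omega_j)$. This bounds the third term. For complex solutions we use \eqref{exp} together with its counterpart for $W^*$.
\end{proof}

\section{The Multiscale Model}

Suppose that $L$ is bounded and every $\omega_j$ is small. Then $\sum\beta_j$ is small, and \eqref{approx} suggests a closed system on $0<\xi\le\pi$. Let $\sigma$ be a variable that increases as $\xi$ decreases, and let $b$ stand for $a-a(\pi)$. The system is
\begin{equation}\label{model}
b_{\sigma t}=-(i+2\ell_t)b_\sigma,\qquad W_\sigma=b_\sigma-2iW\,\Im b_\sigma,\qquad \ell_t=\Im W,
\end{equation}
with $b=0$ and $W=1$ at the left endpoint. In this section we compute its slow dynamics and find a solution that overturns.

\subsection{The Modulation Equation}

The mean rate of stretching is governed by $\B(\sigma)=\Im\int^\sigma\overline b\,db$, which is twice the area swept out by the plane curve $b$.

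\begin{lemma}\label{Avg}
Suppose that $b$ vanishes at the left endpoint and has total variation at most $L\le1$, and that $\ell_t=\Im W$. Suppose that the first two equations of \eqref{model} hold up to errors of $L^1$ norm at most $\E\le1$, and that $|W-1|\le\E$ at the left endpoint. Then
\begin{gather*}
W=1+\overline b+O(L^2+\E),\\
\partial_t(\ell+\Re b)=-2\B+O(L^3+\E),\qquad \B_t=O(L^3+\E).
\end{gather*}
\end{lemma}

\begin{proof}
The linear equation for $W$ gives $W=1+O(L+\E)$, and then the first formula. Substituting it back into \eqref{model}, we find, up to $O(L^3+\E)$,
\[
\ell_t=-\Im b-2\int^\sigma\Re b\,d\Im b,\qquad
\Re b_t=\Im b+2\int^\sigma\Im b\,d\Re b .
\]
The sum is the second formula. For the third, write $\B=\Im\iint_{\sigma''<\sigma'<\sigma}\overline{b_\sigma(\sigma'')}\,b_\sigma(\sigma')$. The rotation $-ib_\sigma$ does not change this expression, and $\ell_t=O(L+\E)$.
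\end{proof}

\subsection{A Solution That Overturns}

We use parameters $\nu$, $\epsilon_0$ and $S$. Here $\nu$ is small, $\epsilon_0$ is much smaller than $\nu$, and $S\ge10$ is arbitrary. From now on constants are absolute unless we say otherwise. Put
\[
\rho(\sigma)=\epsilon_0e^{-|\sigma|}.
\]
Fix a smooth $\psi$ with $0\le\psi'\le\nu$, $\psi'=\nu$ for $\sigma\le-1$, and $\psi=0$ for $\sigma\ge0$. We take initial data $\ell=0$ and $b=A$, where $A$ is smooth, $A=0$ for $\sigma\le-S$, $A'=0$ for $\sigma\ge1$, and
\begin{equation}\label{A}
A'=|A'|e^{i\psi},\qquad |A'|=\rho\ \text{ on }[-S+1,0],\qquad |A'|+|A''|\lesssim\rho .
\end{equation}
Thus $A$ traces a slowly turning logarithmic spiral followed by a straight segment.

We have $b_\sigma=e^{-it-2\ell}A'$, so \eqref{model} is a locally Lipschitz equation for $\ell\in L^\infty$. Set $\theta=-\Im b$. Then $\theta_{t\sigma}=\Re W_\sigma$, so that $W=1+\theta_t+i\ell_t$. The system is therefore equivalent to
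\begin{equation}\label{model2}
\theta_\sigma=-e^{-2\ell}\,\Im(e^{-it}A'),\qquad \ell_{t\sigma}=(1+2\theta_t)\theta_\sigma .
\end{equation}

\begin{proposition}\label{Turn}
There are $A$ as above and $T\le(\nu\epsilon_0^2)^{-1}$ such that the solution exists on $[0,T]$ and
\[
\theta(\sigma,T)=-\pi+O(\epsilon_0/\nu)\qquad\text{for }\sigma\ge1 .
\]
On $[0,T]$ it satisfies $|\ell|+|W|\le M_0$, where $M_0$ depends on $\nu$ and $\epsilon_0$ but not on $S$.
\end{proposition}

\begin{proof}
\textbf{Step 1. The spiral.} Fix $A$ on $\sigma\le0$ subject to \eqref{A}. This determines the solution there. As long as $|\ell|\le1$, Lemma \ref{Avg} applies with $L\lesssim\epsilon_0$ and $\E=0$. Moreover $|\B|\lesssim\nu\epsilon_0^2$, because $|\psi'|\le\nu$. Hence $|\ell|\lesssim\epsilon_0+\nu\epsilon_0^2t$. So the solution exists on $\sigma\le0$, with $|\ell|\le1$, for
\[
0\le t\le2\pi m,\qquad m=\lfloor c_0/(\nu\epsilon_0^2)\rfloor,
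\]
where $c_0$ is a small absolute constant.

Let $\ell^0,\theta^0,b^0$ be the values at $\sigma=0$, and define
\[
y(t)=e^{-2\ell^0}\sin t,\qquad R(t)=\int_0^t(1+2\theta^0_t)\,y\,dt,\qquad R_k=R(2\pi k).
\]
Integration by parts over $[2\pi k,2\pi(k+1)]$ gives
\[
R_{k+1}-R_k=-\big[e^{-2\ell^0}\big]_{2\pi k}^{2\pi(k+1)}+2\int e^{-2\ell^0}\big(\theta^0_t\sin t-\ell^0_t\cos t\big)\,dt .
\]
The boundary term is $O(\epsilon_0^2)$, since $\ell_t^0=-\Im b^0+O(\epsilon_0^2)$ and $b^0_t=-ib^0+O(\epsilon_0^2)$. By Lemma \ref{Avg}, the bracket in the integral equals $\Im(e^{it}b^0)+O(\epsilon_0^2)$. Furthermore
\[
-\Im(e^{it}b^0)=\int_{-S}^0|A'|e^{-2\ell}\sin|\psi|\,d\sigma\simeq\nu\epsilon_0 ,
\]
because the integrand can be negative only for $\sigma\le-\pi/\nu$. Hence $R_k-R_{k+1}\simeq\nu\epsilon_0$. Put
\[
\mu_*=-\frac2{R_{m-1}+R_m}\simeq\frac{\epsilon_0}{c_0},\qquad d=1+\mu_*R_{m-1}=-(1+\mu_*R_m)\simeq\nu\epsilon_0\mu_* .
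\]
We fix $c_0$ so small that $\mu_*\ge\epsilon_0$. We then extend $A$ to $\sigma\ge0$, subject to \eqref{A}, so that $A(1)-A(0)=\mu_*$.

\textbf{Step 2. The segment.} For $\sigma\ge0$ let $\mu=A(\sigma)-A(0)\in[0,\mu_*]$. We claim that, as long as $Z\ne0$, the solution is
\begin{equation}\label{Z}
\ell+i\theta=\ell^0+i\theta^0+\log Z,\qquad Z=1+\mu F,\quad F=R+iy .
\end{equation}
The initial condition $\ell=0$ holds because $F(0)=0$. Next,
\[
\theta_\mu=\Im(F/Z)=y/|Z|^2=e^{-2\ell}\sin t,
\]
which is the first equation of \eqref{model2}. Finally $\ell_{t\mu}=\Re(F_t/Z^2)$ and $\overline Z=Z-2i\mu y$, so
\[
|Z|^2\ell_{t\mu}=R_t+2\mu y\,\Im(F_t/Z)=(1+2\theta_t)y .
\]
This is the second equation.

Let $T=2\pi m-\epsilon_0^2$. Since $R_t\simeq\sin t$ and $R_k$ decreases in steps much smaller than $1$, we have $R\ge R_{m-1}$ on $[0,2\pi m-\pi/2]$. Thus $\Re Z\ge d$ there. On $[2\pi m-\pi/2,T]$ we have $\Im Z\le-c\mu\epsilon_0^2$, and also $\Re Z\ge1/4$ if $\mu\le\mu_*/2$. So $|Z|$ is bounded below on $[0,T]$ in terms of $\nu$ and $\epsilon_0$, which gives $M_0$.

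For $\mu=\mu_*$, the point $Z$ stays in the right half plane and then in the lower half plane. It ends at $Z(T)=-d+O(\epsilon_0^3)$. Its continuous argument at time $T$ is therefore $-\pi+O(\epsilon_0/\nu)$. Since $\theta^0=O(\epsilon_0)$, the proposition follows.
\end{proof}

\section{Estimates of the Remainder over One Period}

The errors in \eqref{approx} are quadratic, which is too large for the $\epsilon^{-2}$ time scale. We now show that over a full period their effect on $e^{2\ell}\zeta$ is cubic.

\subsection{Absence of Quadratic Terms}

\begin{lemma}\label{NoQuad}
Let $z^\lambda$ be real solutions whose data are smooth in $(\xi,\lambda)$, with $z^0=e^{i(\xi+t)}$. Then, in every $C^k$ norm, as $\lambda\to0$,
\[
z^\lambda(\xi,\pm2\pi)=e^{c_\lambda}z^\lambda(\phi_\lambda(\xi),0)+O(\lambda^3),
\]
with real $c_\lambda=O(\lambda^2)$ and $\phi_\lambda(\xi)=\xi+O(\lambda^2)$.
\end{lemma}

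\begin{proof}
In the frame rotating with unit speed, the boundary is a polar graph with logarithmic radius $h=\lambda h_1+\lambda^2h_2+O(\lambda^3)$. It obeys an autonomous equation, whose linear part is Kelvin's equation $h_t=-Hh$. By dilation invariance the right side of the full equation is unchanged when a constant is added to $h$. Thus
\[
\partial_th_2+Hh_2=\mathcal Q(h_1,h_1),
\]
where the bilinear term $\mathcal Q$ sees only the nonconstant part of $h_1$. That part has time frequencies $\pm1$, so the forcing has time frequencies $0$ and $\pm2$. On nonconstant modes $e^{tH}$ has frequencies $\pm1$, and Duhamel's integral over a period vanishes. Hence $h(\pm2\pi)-h(0)=c_\lambda+O(\lambda^3)$.

To first order, the angular velocity of a boundary particle is linear in the nonconstant part of $h_1$. It therefore has mean zero over a period, and the polar angle of each particle changes by $O(\lambda^2)$.
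\end{proof}

\subsection{The Cubic Estimates}

Let $\Delta$ denote the change from $t=0$ to $t=-2\pi$ at a fixed label. For $0<\xi\le\pi$ put
\[
\B_\zeta(\xi)=\Im\iint_{\xi<\xi'<\xi''<\pi}\overline{\zeta(\xi'',0)}\,\zeta(\xi',0)\,d\xi'd\xi'' .
\]

\begin{proposition}\label{Period}
Let $z$ be a smooth real solution, let $\omega_j,\beta_j,L$ refer to $t=0$, and suppose that $L$ is sufficiently small. Then $\omega_j(t)\lesssim\omega_j$ for $-2\pi\le t\le0$, and
\begin{enumerate}
\item $|e^{2\Delta\ell}\zeta(-2\pi)-\zeta(0)|_j\lesssim L\beta_j$;
\item $[\Delta\ell]_j\lesssim L\omega_j$ and $|\Delta\ell|\lesssim L^2$;
\item $|\Delta\varkappa|_j\lesssim L^2\omega_j$;
\item $\Delta\ell(\xi)=4\pi\B_\zeta(\xi)+O\big(L^3+\sum_{k\le j}\beta_k\big)$ for positive $\xi\in D_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
For complex $\lambda$ with $|\lambda|\le c/L$, consider the data
\[
z^\lambda=e^{i\xi}+\lambda(z-e^{i\xi}),\qquad z^{*\lambda}=e^{-i\xi}+\lambda(\overline z-e^{-i\xi}).
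\]
Their envelope is $O(|\lambda|\omega_j)$. If $c$ is small, Proposition \ref{Lead} and a continuity argument preserve this bound for $|t|\le2\pi$, with $M=2$. Because $z$ is smooth, $2^{\gamma j}\omega_j$ is bounded. So the solutions stay bounded in $C^{1,\gamma}$, exist for the whole period, and depend holomorphically on $\lambda$.

Consider the three holomorphic functions of $\lambda$
\[
e^{2\Delta\ell}\zeta(-2\pi)-\zeta(0),\qquad \Delta\ell,\qquad \Delta\varkappa .
\]
By Proposition \ref{Lead}, on $|\lambda|=c/L$ they are bounded, in the norms of (1)--(3), by constant multiples of
\[
(\omega_j/L)(\omega_j/L+2^{-\gamma j}),\qquad \omega_j/L,\qquad \omega_j/L .
\]
They vanish at $\lambda=0$ to orders at least $3$, $2$ and $3$. This follows from Lemma \ref{NoQuad}, since $\zeta$ and $\varkappa$ are $O(\lambda)$ and have the invariances noted after \eqref{zeta}. The Schwarz lemma, evaluated at $\lambda=1$, gives (1)--(3).

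For (4), apply Lemma \ref{Avg} to $b=a-a(\pi)$ on $[\xi,\pi]$. Since $\theta_\xi=-\Im a_\xi$, Proposition \ref{Lead} verifies its hypotheses with $\E\lesssim\sum_{k\le j}\beta_k$. Thus $\Delta(\ell+\Re b)=4\pi\B+O(L^3+\E)$. By \eqref{approx} and (2) we have $\Delta b=O(L^3+\E)$ and $\B=\B_\zeta+O(\E)$.
\end{proof}

The same argument shows that nothing can happen before the cubic time scale.

\begin{proposition}\label{Life}
Let $0<\alpha<1$. Suppose that a smooth patch has logarithmic polar radius $h$, and that $\delta=\|h'\|_{C^\alpha}$ is small. Then it remains a polar graph, with $\|h'\|_{C^\alpha}\le C_\alpha\delta$, for $|t|\le c_\alpha\delta^{-2}$.
\end{proposition}

\begin{proof}
After a dilation we may assume that $h$ has mean zero. Take $z(0)=e^{h+i\xi}$ and write $z(\pm2\pi)=e^{\tilde h+i(\xi+V)}$. The flow is bounded and holomorphic on a complex $C^{1,\alpha}$ ball about the circle. So Lemma \ref{NoQuad} and the Schwarz lemma give
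\[
\|\tilde h'-h'\|_{C^\alpha}\le C_\alpha\delta^3,\qquad \|V\|_{C^{1,\alpha}}\le C_\alpha\delta^2 .
\]
The new logarithmic radius is $\tilde h\circ(\mathrm{id}+V)^{-1}$. Hence $\delta$ increases by at most $C_\alpha\delta^3$ per period, and we iterate.
\end{proof}

\subsection{Recovering the Curve from $\zeta$ and $\varkappa$}

The term $2^{-\gamma j}\omega_j$ in $\beta_j$ comes from the curvature of the disk. We control it by the weak norm
\[
\varpi=\big\||x|^{(1+\gamma)/2}\varkappa\big\|_{L^2(dx)},
\]
computed with normalized arclength $x$ as the label.

\begin{lemma}\label{Ell}
Parametrize a smooth curve by $x$, and apply a similarity so that $\ell=0$ and $\theta(\pi)=0$. If $L$ is sufficiently small, then
\begin{gather}
2^{-\gamma j}\omega_j\lesssim2^{-\gamma j/2}\varpi,\qquad \varpi(-2\pi)\le(1+CL^2)\varpi(0),\label{weak}\\
\omega_j\lesssim\sup_k2^{-\gamma|k-j|}\big(|\zeta|_k+2^{-\gamma k}\omega_k\big).\label{ell}
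\end{gather}
\end{lemma}

\begin{proof}
Here $\varkappa=\theta_x$, so $[\theta]_j\lesssim\sum_{k\le j}|\varkappa|_k$. Young's inequality gives
\[
\sum_j2^{-\gamma j}\omega_j^2\lesssim\sum_j2^{-\gamma j}|\varkappa|_j^2\simeq\varpi^2,
\]
which proves the first part of \eqref{weak}. By Proposition \ref{Period}(3), the weighted norm of $\Delta\varkappa$ is then $O(L^2\varpi)$. By Proposition \ref{Period}(2), the passage to the new arclength fixes $0$ and has Jacobian $1+O(L^2)$. This proves the second part.

To prove \eqref{ell} we must compare the two sides of the origin. The function $\varphi=r_j/(1+r_j-e^{-ix})$ has no positive frequencies, while $a_x$ has only negative ones. So $\int a_x\varphi=0$. Since $|\varphi-1|\lesssim|x|/r_j$ and $|\varphi|\lesssim r_j/|x|$,
\[
|a(r_j)-a(-r_j)|=\Big|\int a_x\big(\mathbf 1_{|x|\le r_j}-\varphi\big)\Big|\lesssim\sum_k2^{-|k-j|}|a_x|_k .
\]
As $\theta_x=-\Im a_x$, the same sum bounds $[\theta]_j$. By \eqref{approx}, $|a_x|_k\lesssim|\zeta|_k+2^{-\gamma k}\omega_k+L\omega_k$. Pass to the envelope and absorb the last term.
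\end{proof}

\section{Overturning from Small Data}

We prescribe the patch at $t=0$, and show that it overturns in the future and is very close to a disk in the distant past. The parameters are chosen in the following order: $\nu$ small, then $\epsilon_0$ small, then a new parameter $N$ large. None of them depends on $S$. Let $A,T,M_0$ be as in Proposition \ref{Turn}.

\subsection{Construction of the Patch at Time Zero}

Set
\[
\sigma(\xi)=\frac1N\log\frac\pi{|\xi|}-2S,\qquad
\theta_*=-\Im A(\sigma)+\frac\pi{2N}\,\mathrm{sgn}(\xi)\,\Re A'(\sigma),\qquad
\zeta_*=\partial_\xi A(\sigma(\xi)).
\]
The function $\theta_*$ is smooth, is constant near $0$, and is supported in $|\xi|\le\pi e^{-NS}$. Define $z(\cdot,0)$ by \eqref{lt} with
\[
q=e^{i\theta_*}-c_*e^{-i\xi},\qquad c_*=\frac1{2\pi}\int_\T e^{i(\xi+\theta_*)}\,d\xi=O(\epsilon_0e^{-NS}).
\]
The constant $c_*$ closes the curve, which is smooth and simple because $q=1+O(\epsilon_0)$. Below, $\rho$ denotes $\rho(\sigma(\xi))$ on the shell in question, where it varies by a factor $1+O(1/N)$.

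\begin{lemma}\label{Data}
At $t=0$ we have $|\ell|+|\theta-\theta_*|\lesssim e^{-NS}$ and
\[
\omega_j\lesssim\rho/N,\qquad \varpi\lesssim e^{-\gamma NS/2},\qquad
|e^{2\ell}a_\xi-\zeta_*|_j+|e^{2\ell}\zeta-\zeta_*|_j\lesssim\rho/N^2 .
\]
\end{lemma}

\begin{proof}
The first bound is immediate. From \eqref{A} and the support of $\theta_*$ we get
\[
\omega_j\lesssim\min\big(\rho/N,\ e^{-\gamma NS}2^{\gamma j}\big).
\]
This implies the bound for $\varpi$. It also gives $\beta_j\lesssim\rho/N^2$, because for large $N$
\begin{equation}\label{tiny}
e^{-\gamma NS/2}2^{-\gamma j/2}\le\rho/N^2 .
\end{equation}

Let $\sigma^j=\sigma(r_j)$. The function $g=-N^{-1}A'(\sigma^j)\log(1-e^{-i\xi})$ has only negative frequencies, so $2iP_0\Im g=g$. We have
\[
\log(1-e^{-i\xi})=\log|\xi|+\tfrac{i\pi}2\,\mathrm{sgn}\,\xi+O(\xi),
\]
with a remainder that is smooth near $0$. Hence \eqref{A} gives
\[
[\theta_*+\Im g]_k\lesssim N^{-2}\rho(\sigma^j)2^{\gamma|k-j|}+N^{-1}|A'(\sigma^j)|2^{-k}.
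\]
The last term is present only if $2^{-j}\le e^{-NS}$. Its contribution, and that of $c_*$, are covered by \eqref{tiny}. So $\langle\theta+\Im g\rangle_j\lesssim\rho/N^2$, and Proposition \ref{Cauchy} gives $|a_\xi-g_\xi|_j\lesssim\rho/N^2$. In the same way $|g_\xi-\zeta_*|_j\lesssim\rho/N^2$. The statement for $\zeta$ now follows from \eqref{approx}.
\end{proof}

\subsection{The Evolution for Positive Times}

\begin{proposition}\label{Fwd}
We have $\theta(0,T)=-\pi+O(\epsilon_0/\nu)$ and $\|q(\cdot,T)-1\|_{L^1}\le\epsilon_0$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $\nu$ and $\epsilon_0$, but not on $N$ or $S$. Consider a time interval in $[0,T]$, starting at $0$, on which $|\ell|+|W|\le M_0+1$. By \eqref{grow} and Lemma \ref{Data}, $\omega_j(t)\lesssim\rho/N$. So the A Priori Assumption persists, and $\sum_j\beta_j\lesssim1/N$. By \eqref{approx} and Lemma \ref{Data}, the relations
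\[
a_\xi=e^{-it-2\ell}\zeta_*,\qquad W_\xi=a_\xi-2iW\,\Im a_\xi,\qquad \theta_\xi=-\Im a_\xi
\]
hold up to $O(1/N)$ in $L^1(0,\pi)$. At $\xi=\pi$, both $W-1$ and $\theta$ are $O(1/N)$.

Let $\tilde\ell,\tilde\theta,\tilde W$ be the solution from Proposition \ref{Turn}, evaluated at $\sigma(\xi)$. Gronwall's inequality in $\xi$ gives, on $(0,\pi]$,
\[
\sup|W-\tilde W|+\sup|\theta-\tilde\theta|\lesssim\sup|\ell-\tilde\ell|+1/N .
\]
Since $\partial_t(\ell-\tilde\ell)=\Im(W-\tilde W)$, Gronwall's inequality in $t$ shows that all three differences are $O(1/N)$. The values at $-\xi$ differ from those at $\xi$ by $O(\omega_j)$, so the same is true on all of $\T$. For large $N$ this improves the assumed bound, which therefore holds on $[0,T]$. The conclusions follow from Proposition \ref{Turn} and the fact that $\tilde\ell=\tilde\theta=0$ for $|\xi|\ge\pi e^{-NS}$.
\end{proof}

\subsection{Long-Time Decay for Negative Times}

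For integers $n\ge0$ define
\[
\epsilon_n=\epsilon_0(1+\nu\epsilon_0^2n)^{-1/2},\qquad \sigma_n=\log(\epsilon_n/\epsilon_0).
\]
Let $n_*$ be the largest $n$ with $\sigma_n\ge-S/2$. We will see that at time $-2\pi n$ the wave has slope $O(\epsilon_n)$, and that its curvature is concentrated near $\sigma=\sigma_n$. Since $\sigma_n-\sigma_{n+1}\simeq\nu\epsilon_n^2$, we have for all $\sigma$
\begin{equation}\label{sums}
\sum_n\epsilon_n^2e^{-|\sigma-\sigma_n|/2}\lesssim\frac1\nu,\qquad
\sum_n\epsilon_n^3\lesssim\frac{\epsilon_0}\nu,\qquad
\sum_{n\le n_*}\epsilon_n^2\lesssim\frac S\nu .
\end{equation}
Put $w_n=e^{-2\ell(\xi,-2\pi n)}$ and $u_n=\rho w_n/N$.

\begin{proposition}\label{Bwd}
There is an absolute constant $K$ such that at $t=-2\pi n$, $0\le n\le n_*$, in the original label $\xi$,
\begin{align}
\rho w_n&\le K\epsilon_ne^{-|\sigma-\sigma_n|/2},\label{B1}\\
|e^{2\ell}\zeta-\zeta_*|_j&\le N^{-3/2}\rho,\label{B2}\\
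\operatorname{osc}_{D_j}\ell&\le N^{-1/2}.\label{B3}
\end{align}
Moreover $|\ell|\lesssim S/\nu$. When the curve is normalized as in Lemma \ref{Ell}, its envelope on the shell containing $x(\xi)$ is $O(u_n(\xi))$, and $L\lesssim\epsilon_n$.
\end{proposition}

\begin{proof}
For $n=0$, \eqref{B1}--\eqref{B3} follow from Lemma \ref{Data}. Suppose that they hold up to the index $n$, and that the last sentence of the proposition holds for smaller indices. Then $|\ell|\lesssim S/\nu$ by Proposition \ref{Period}(2) and \eqref{sums}.

\textbf{Step 1. Change of label.} By \eqref{B3}, $x_\xi$ varies by a factor $1+O(N^{-1/2})$ over adjacent shells, on both sides of the origin. Hence $|x(\xi)|\simeq|\xi|\,x_\xi(\xi)$. Each shell in either variable is covered by a bounded number of shells in the other, and the norms $|\cdot|_j$ of a density on corresponding shells are comparable. The quantity $u_n$ also varies by a factor $1+O(N^{-1/2})$ per shell in $\xi$. So its values on the $j$th and $k$th shells in $x$ have ratio $O(2^{\gamma|k-j|})$. We may thus transfer estimates between the two labels, with constants independent of $n$.

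\textbf{Step 2. The envelope.} Use the label $x$. The quantity $L$ is small, by Lemma \ref{Data} if $n=0$ and by Proposition \ref{Period} for the preceding period otherwise. From \eqref{weak}, \eqref{sums} and Lemma \ref{Data}, on the shell containing $x(\xi)$,
\[
2^{-\gamma j}\omega_j\lesssim e^{CS/\nu-\gamma NS/2}|\xi|^{\gamma/2}.
\]
On the other hand $u_n\ge\epsilon_0N^{-1}e^{-CS/\nu}(|\xi|/\pi)^{1/N}$. For large $N$ it follows that $2^{-\gamma j}\omega_j\le u_n^2$, uniformly in $S$. By \eqref{B2} we have $|\zeta|_j\lesssim u_n$. Now \eqref{ell} and \eqref{B1} give
\[
\omega_j\lesssim u_n,\qquad \beta_j\lesssim u_n^2,\qquad L\lesssim\epsilon_n .
\]
This proves the last sentence of the proposition for $n$. In the remaining steps $n<n_*$.

\textbf{Step 3. The remainder.} Return to the label $\xi$. By Proposition \ref{Period}(1),(2) and \eqref{B1}, over the next period
\[
\frac N\rho\,|\Delta(e^{2\ell}\zeta)|_j+\operatorname{osc}_{D_j}\Delta\ell\lesssim\epsilon_nu_n\lesssim N^{-1}\epsilon_n^2e^{-|\sigma-\sigma_n|/2}.
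\]
By \eqref{sums}, the sum over all periods so far is $O(1/(\nu N))$. Together with Lemma \ref{Data}, this proves \eqref{B2} and \eqref{B3} for $n+1$.

\textbf{Step 4. The modulation equation.} Take $\xi>0$ and regard $w_n$ as a function of $\sigma$. Define
\[
B_n(\sigma)=8\pi\iint_{\sigma''<\sigma'<\sigma}\big(\sin(\psi(\sigma')-\psi(\sigma''))\big)_+\,(|A'|w_n)(\sigma')\,(|A'|w_n)(\sigma'')\,d\sigma'd\sigma'' .
\]
This function is nonnegative and nondecreasing. Let $p_n=\min(1,e^{\sigma-\sigma_n})$. By \eqref{B1}, the sum of $u_n$ over the shells outside $\xi$ is $O(\epsilon_np_n^{1/2})$.

If we omit the positive part in $B_n$, we obtain $8\pi\B_\zeta$ with $\zeta$ replaced by $w_n\zeta_*$. By \eqref{B2} this replacement costs $O(N^{-1/2}\epsilon_n^2p_n)$. The positive part matters only where $\sigma'-\sigma''\ge\pi/\nu$, so by \eqref{B1} omitting it costs $O(e^{-1/\nu}\epsilon_n^2p_n)$. Also $\sum_{k\le j}\beta_k\lesssim\epsilon_n^2p_n/N$. The fact that $x=\pi$ and $\xi=\pi$ may be different points costs $O(\omega_0)$, which obeys the same bound. Proposition \ref{Period}(4) now yields
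\begin{equation}\label{mod}
|\log w_{n+1}-\log w_n+B_n|\le e_n:=C\epsilon_n^3+C(e^{-1/\nu}+N^{-1/2})\epsilon_n^2p_n .
\end{equation}
The same holds for the earlier indices. Let $E_k=\sum_{i<k}e_i$ and $\sigma^-=\min(\sigma,0)$. Comparing the sum with an integral, as in \eqref{sums}, our choice of parameters gives
\begin{equation}\label{E}
E_k\le\tfrac16\big(1+(\sigma^--\sigma_k)_+\big).
\end{equation}

\textbf{Step 5. The Riccati inequality.} Both $B_k$ and $e_k$ are nondecreasing in $\sigma$. Inserting \eqref{mod} in the definition of $B_{k+1}$, we find for $k\le n$
\[
B_{k+1}\ge e^{-2e_k}\int^\sigma e^{-2B_k}\,dB_k=e^{-2e_k}e^{-B_k}\sinh B_k\ge e^{-2e_k-B_k}B_k .
\]
With $U_k=\sum_{i<k}B_i$, this gives $B_ke^{U_k}\ge B_0e^{-2E_k}$. Since $e^{U_{k+1}}-e^{U_k}\ge B_ke^{U_k}$, we obtain $e^{U_k}\ge1+kB_0e^{-2E_k}$ for $k\le n+1$. Summing \eqref{mod}, we conclude that
\begin{equation}\label{w}
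w_k\le\frac{2e^{3E_k}}{1+kB_0}.
\end{equation}

Let $k=n+1$. If $\sigma\le\sigma_k$, then \eqref{E} and \eqref{w} give $\rho w_k\le4\epsilon_ke^{\sigma-\sigma_k}$.

If $\sigma\ge\sigma_k$, restrict the integral defining $B_0$ to $[\sigma^--3,\sigma^--1]^2$. By \eqref{A}, $B_0\gtrsim\nu\epsilon_0^2e^{2\sigma^-}$, and hence $1+kB_0\gtrsim e^{2(\sigma^--\sigma_k)}$. Since $\rho=\epsilon_ke^{\sigma^--\sigma_k}e^{-(\sigma-\sigma^-)}$, \eqref{E} and \eqref{w} give
\[
\rho w_k\le C\epsilon_ke^{-(\sigma-\sigma_k)/2}.
\]
This last constant does not depend on $K$. By \eqref{B3}, the same bounds hold for $\xi<0$ after doubling the constants. Taking $K=2\max(C,4)$ proves \eqref{B1} for $n+1$.
\end{proof}

\subsection{The Main Result}

\begin{theorem}\label{Main}
Let $0<\eta<1$. There are $\alpha>0$ and $C$, depending only on $\eta$, with the following property. For every $0<\epsilon\le1/C$ there is $h\in C^\infty(\T)$ with
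\[
\|h\|_{C^1}\le C\epsilon,\qquad \|h\|_{C^{1,\alpha}}\le C\epsilon^{1-\eta},
\]
such that $\Omega(0)=\{re^{ix}:r<e^{h(x)}\}$ has area $\pi$ and centroid $0$, and the resulting vortex patch overturns. More precisely, at some time $0<t\le C\epsilon^{-2}$ there is a point $p\in\partial\Omega(t)$, with outer unit normal $\mathbf n$, such that
\[
|\mathbf n+p|<\eta .
\]
In particular $\mathbf n\cdot p<0$, and $\Omega(t)$ is not star-shaped about its centroid.
\end{theorem}

\begin{proof}
Choose the parameters as above, with $\epsilon_0/\nu$ small in terms of $\eta$, and let $S=2\log(1/\epsilon)$. Translate the solution so that its centroid, which is conserved, is $0$.

By Proposition \ref{Fwd}, $z(\cdot,T)$ is within $O(\epsilon_0)$ of a translate of $e^{i(\xi+T)}$ in $W^{1,1}$. The area and the first moments are boundary integrals. So the area is $\pi+O(\epsilon_0)$, and the translation is $O(\epsilon_0)$. At $\xi=0$ we therefore have
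\[
p=e^{iT}+O(\epsilon_0),\qquad \mathbf n=e^{i(T+\theta(0,T))}=-e^{iT}+O(\epsilon_0/\nu).
\]
After a dilation that makes the area exactly $\pi$, this gives $|\mathbf n+p|<\eta$.

From now on constants may depend on $\eta$. Take $-2\pi n_*$ as the new initial time. We have $n_*\lesssim\epsilon^{-2}$ and $\epsilon_{n_*}\lesssim\epsilon$. At that time, in the arclength label, Proposition \ref{Bwd} gives $L\lesssim\epsilon$, so that $|\theta|\lesssim\epsilon$. Since $\rho\le e^{2S}|\xi|^{1/N}$ and $|\ell|\lesssim S$, it also gives, for some $C_1$,
\[
[\theta]_j\lesssim\min\big(\epsilon,\ \epsilon^{-C_1}r_j^{1/N}\big)\le\epsilon^{1-\eta}r_j^{\alpha},\qquad \alpha=\frac\eta{(1+C_1)N}.
\]
On each shell $H^1$ embeds in $C^{1/2}$, so $\|\theta\|_{C^\alpha}\lesssim\epsilon^{1-\eta}$.

The boundary is thus within $O(\epsilon)$ of a circle in $C^1$, and within $O(\epsilon^{1-\eta})$ in $C^{1,\alpha}$. By the normalization of area and centroid, this circle may be taken to be the unit circle. Writing the boundary in polar coordinates gives $h$.
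\end{proof}

The theorem shows that the Rankine vortex is not Lyapunov stable in $C^{1,\alpha}$. If $\delta=\|h\|_{C^{1,\alpha}}$, our solutions overturn by the time $C\delta^{-2/(1-\eta)}$, while by Proposition \ref{Life} no solution can do so before $c\delta^{-2}$. The exponent in the time of overturning is therefore optimal, up to a loss that can be made arbitrarily small by decreasing $\alpha$.

\appendix

\section{Glossary of Symbols}

\begin{tabular}{ll}
$\ell,\theta,W$ & logarithmic stretching, tangent angle, and their rate, \eqref{lt}--\eqref{W}\\
$x,\varkappa,\zeta$ & normalized arclength and the two curvature densities, \eqref{zeta}\\
$\omega_j,L,\beta_j$ & the envelope, its sum, and the size of the errors, \S2.1\\
$b,\B$ & the model amplitude and twice its swept area, \S3\\
$A,\rho,\nu,\epsilon_0,S$ & the spiral profile and its parameters, \S3.2\\
$N,\sigma$ & the scale parameter and the slow variable, \S5.1\\
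$\epsilon_n,\sigma_n,w_n$ & amplitude, active scale, and $e^{-2\ell}$ at time $-2\pi n$, \S5.3
\end{tabular}

\section{Estimates of the Cauchy Integral on Shells}

We prove Proposition \ref{Cauchy}. By rotation invariance we may take $t=0$. Let
\[
G(\xi,\xi')=\frac{z(\xi')-z(\xi)}{e^{i\xi'}-e^{i\xi}} .
\]
This is an average of $q$ over the shorter arc from $\xi$ to $\xi'$, against a complex weight of modulus $O(1/|\xi-\xi'|)$. Let $\xi\in D_j$, $\xi'\in D_k$ and $l=\min(j,k)$. Then \eqref{sum} gives $G=q_l+O(\omega_l)$. Hence
\begin{equation}\label{G}
|G|\simeq1,\qquad G=q_j+O(2^{\gamma|k-j|}\omega_j).
\end{equation}
In particular the curve is chord-arc.

Subtracting $f_j$ from $f$, we may assume that
\[
\sum_k2^{-(1-\gamma)|k-j|}\|f\|_k\lesssim\langle f\rangle_j .
\]
Use a smooth cutoff to write $f=f^{(1)}+f^{(2)}$, where $f^{(1)}$ is supported in $\tilde D=\{r_j/8\le|\xi|\le4r_j\}$ and $f^{(2)}$ vanishes for $r_j/4\le|\xi|\le2r_j$. Let $\mathcal K(\xi,\xi')=z_\xi(\xi')/(z(\xi')-z(\xi))$, and let $\mathcal K_0$ be the same kernel for the circle.

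\emph{The far part.} On $D_j$ we have $P_zf^{(2)}=-\frac1{2\pi i}\int\mathcal Kf^{(2)}d\xi'$. For $\xi_1,\xi_2\in D_j$, and $\xi'\in D_k$ in the support of $f^{(2)}$,
\[
\mathcal K(\xi_1,\xi')-\mathcal K(\xi_2,\xi')=\frac{q(\xi')G(\xi_1,\xi_2)}{G(\xi_1,\xi')G(\xi_2,\xi')}\,\big(\mathcal K_0(\xi_1,\xi')-\mathcal K_0(\xi_2,\xi')\big).
\]
By \eqref{G} the first factor is $1+O(2^{\gamma|k-j|}\omega_j)$. The second is $O(|\xi_1-\xi_2|(r_j+r_k)^{-2})$. Since $r_jr_k(r_j+r_k)^{-2}\le2^{-|k-j|}$, summation in $k$ proves both estimates for $f^{(2)}$. When $j=0$ we also need the supremum. It is bounded in the same way, using $\mathcal K=q(\xi')G^{-1}\mathcal K_0$ and $|\mathcal K_0|\lesssim1$.

\emph{The near part.} We have $r_j^{1/2}\|f^{(1)}_\xi\|_{L^2}\lesssim\langle f\rangle_j$. The estimate for $P_0f^{(1)}$ follows, since $P_0$ is bounded on $L^2$, commutes with $\partial_\xi$, and takes values of mean zero. Next, $\mathcal K-\mathcal K_0=\partial_{\xi'}\log G$, so
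\[
(P_z-P_0)f^{(1)}(\xi)=\frac1{2\pi i}\int f^{(1)}_\xi(\xi')\log\frac{G(\xi,\xi')}{q_j}\,d\xi' .
\]
On $\tilde D\times\tilde D$ the logarithm is $O(\omega_j)$, and
\[
|\partial_\xi\log G|=\frac{|q(\xi)/G-1|}{|e^{i\xi}-e^{i\xi'}|}\lesssim\omega_j\,r_j^{-1/2}|\xi-\xi'|^{-1/2}.
\]
This follows from \eqref{G} if $|\xi-\xi'|\gtrsim r_j$, and from $\|q_\xi\|_{L^2(\tilde D)}\lesssim\omega_jr_j^{-1/2}$ otherwise. The Cauchy--Schwarz inequality now bounds the supremum on $D_j$ by $C\omega_j\langle f\rangle_j$. Schur's test gives the same bound for the derivative in the norm $|\cdot|_j$. \qed

\begin{thebibliography}{99}

\bibitem{BC} A. Bertozzi and P. Constantin, Global regularity for vortex patches, \emph{Comm. Math. Phys.} 152 (1993).

\bibitem{BH} J. Biello and J. K. Hunter, Nonlinear Hamiltonian waves with constant frequency and surface waves on vorticity discontinuities, \emph{Comm. Pure Appl. Math.} 63 (2010).

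\bibitem{Bu} J. Burbea, Motions of vortex patches, \emph{Lett. Math. Phys.} 6 (1982).

\bibitem{Ch} J.-Y. Chemin, Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels, \emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1993).

\bibitem{CJ} K. Choi and I.-J. Jeong, Stability and instability of Kelvin waves, \emph{Calc. Var. Partial Differential Equations} 61 (2022).

\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\mathbb R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, \emph{Ann. PDE} 11 (2025).

\bibitem{DZ} G. S. Deem and N. J. Zabusky, Vortex waves: stationary ``V states,'' interactions, recurrence, and breaking, \emph{Phys. Rev. Lett.} 40 (1978).

\bibitem{Dr} D. G. Dritschel, The repeated filamentation of two-dimensional vorticity interfaces, \emph{J. Fluid Mech.} 194 (1988).

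\bibitem{DCG} D. G. Dritschel, A. Constantin and P. Germain, The onset of filamentation on vorticity interfaces in two-dimensional Euler flows, \emph{J. Fluid Mech.} (2025).

\bibitem{El} T. M. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\mathbb R^3$, \emph{Ann. of Math.} 194 (2021).

\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, On singular vortex patches, II: long-time dynamics, \emph{Trans. Amer. Math. Soc.} 373 (2020).

\bibitem{EJo} T. M. Elgindi and M. J. Jo, Cusp formation in vortex patches, preprint (2025).

\bibitem{HI} J. K. Hunter and M. Ifrim, Enhanced life span of smooth solutions of a Burgers--Hilbert equation, \emph{SIAM J. Math. Anal.} 44 (2012).

\bibitem{HMSZ} J. K. Hunter, R. C. Moreno-Vasquez, J. Shu and Q. Zhang, On the approximation of vorticity fronts by the Burgers--Hilbert equation, \emph{Asymptot. Anal.} 129 (2022).

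\bibitem{KL} A. Kiselev and C. Li, Global regularity and fast small-scale formation for Euler patch equation in a smooth domain, \emph{Comm. Partial Differential Equations} 44 (2019).

\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante and S. Terracina, Transfer of energy for pure-gravity water waves with constant vorticity, arXiv:2604.08343 (2026).

\bibitem{Mo} G. Moschidis, A proof of the instability of AdS for the Einstein--massless Vlasov system, \emph{Invent. Math.} 231 (2023).

\bibitem{SV} T. C. Sideris and L. Vega, Stability in $L^1$ of circular vortex patches, \emph{Proc. Amer. Math. Soc.} 137 (2009).

\bibitem{Ke} W. Thomson (Lord Kelvin), Vibrations of a columnar vortex, \emph{Philos. Mag.} 10 (1880).

\bibitem{TW} N. Totz and S. Wu, A rigorous justification of the modulation approximation to the 2D full water wave problem, \emph{Comm. Math. Phys.} 310 (2012).

\bibitem{WP} Y. H. Wan and M. Pulvirenti, Nonlinear stability of circular vortex patches, \emph{Comm. Math. Phys.} 99 (1985).

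\bibitem{Wu} S. Wu, Almost global wellposedness of the 2-D full water wave problem, \emph{Invent. Math.} 177 (2009).

\end{thebibliography}

\end{document}
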